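# Factorization of Loops of Diffeomorphisms and Global Solutions of the Pavlov Equation with Large Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Pavlov equation is a quasilinear wave equation in $2+1$ dimensions which comes from a pair of Lax equations on a Poisson algebra. We solve the associated factorization problem without any smallness assumption. It follows that all smooth, compactly supported Cauchy data, on a characteristic or a space-like plane, give rise to global smooth solutions. These solutions decay like $t^{-1/2}$, and their limiting profiles are given by the Loewner driving functions of the scattering curves.

## 1. Introduction

A classical $r$-matrix serves two purposes [STS]. It supplies Poisson structures for Lax equations, and it reduces their solution to a factorization problem in the corresponding group. For Lax equations on Poisson algebras, which include the dispersionless hierarchies, the first half of this program was carried out by Li [L]. He pointed out [L, Remark 6.12] that the second half leads to a factorization problem for symplectic diffeomorphisms, and he left its analysis open. This is a nonlinear Riemann–Hilbert problem, and it has been used very successfully at the formal level [TT, MS1]. It cannot always yield global smooth solutions, because solutions of the Benney and dispersionless KP equations break. It is therefore natural to ask whether any such equation in several space dimensions can be solved globally for *arbitrary* data.

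The standard test case for a rigorous theory is the Pavlov equation [P, D]
$$
v_{xt}+v_{yy}+v_xv_{xy}-v_yv_{xx}=0. \tag{1.1}
$$
It belongs to the universal hierarchy of [MAS], and it governs the Lorentzian hyper-CR Einstein–Weyl structures [D]. Manakov and Santini gave a formal inverse scattering transform and formal long time asymptotics for it [MS2]. Grinevich, Santini and Wu [GSW] justified the transform and proved global existence for *small* data on the plane $t=0$. Wu [Wu] treated large data for a *short* time. Since the nonlinearity is a null form, small data on a space-like plane also fall under the theory of Alinhac [A]. To our knowledge, it has remained unknown whether large solutions stay smooth.

In this paper we show that they do. Every $v_0\in C_c^\infty(\mathbb R^2)$ is the initial value of a unique global smooth solution of (1.1) which vanishes for large $x$. Global existence and uniqueness also hold for the ordinary Cauchy problem, under the sole condition that the initial plane be space-like. All these solutions decay like $t^{-1/2}$, and we compute their limiting profiles. We assume compact support throughout, whereas [GSW] allows rapid decay in $x$.

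Several ideas come from earlier work. The use of the Beltrami equation and of a Riemann problem with shift in the direct transform is due to [MS2, GSW]. Nonlinear Riemann problems were applied to a related wave equation by Zakharevich [Z]. LeBrun and Mason [LM] used holomorphic disks to construct Einstein–Weyl spaces from large data at conformal infinity.

In [GSW], smallness makes the inverse problem a contraction. We regard the scattering data instead as a family of embedded curves, which may wind a great deal and need not be graphs. The inverse problem is then a noncompact version of the scalar problem of Shnirel'man [Sh] and Forstnerič [F]. We obtain an a priori bound for it by adapting Forstnerič's device of rational approximation.

Section 2 contains the Lax formulation and the facts from function theory that we need. In Section 3 we state the main theorem and construct the scattering data. Section 4 solves the factorization problem, and Section 5 deduces existence and uniqueness. Section 6 is devoted to the long time behaviour.

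## 2. Preliminaries

Let $\mathcal A$ be the algebra of formal Laurent series in $\lambda^{-1}$ whose coefficients are smooth functions of $(x,p)\in T^*\mathbb R$. With the bracket $[f,g]=f_pg_x-f_xg_p$ it is a Poisson algebra. Let $R$ be the projection onto the nonnegative powers of $\lambda$ minus the projection onto the negative powers. Then $R$ is a classical $r$-matrix, and
$$
\partial L/\partial t_n=-\tfrac12\,[R(\lambda^nL),L] \tag{2.1}
$$
are Lax equations in the sense of [L, Definition 2.6].

Put $y=t_1$, $t=t_2$ and $L=p/m_x=p(1+v_x\lambda^{-1}-v_y\lambda^{-2}+\cdots)$. The first two flows follow from the linear system
$$
dm=m_x\,\omega_\lambda,\qquad \omega_\lambda=dx-(\lambda+v_x)\,dy-(\lambda^2+\lambda v_x-v_y)\,dt. \tag{2.2}
$$
Wherever $m_x\neq0$, cross-differentiation of (2.2) gives (1.1).

The principal symbol of (1.1) is the Lorentzian form $Q(k)=k_xk_t+k_y^2+v_xk_xk_y-v_yk_x^2$. Its polar form satisfies
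$$
Q(\omega_\lambda,\omega_\mu)=-\tfrac12(\lambda-\mu)^2,\qquad Q(\omega_\lambda,dt)=\tfrac12,\qquad Q(dt,dt)=0. \tag{2.3}
$$
Thus $dt$ and all the $-\omega_\lambda$, $\lambda\in\mathbb R$, lie on the same half of the null cone.

We write $\mathbb H$ for the upper half-plane, $\langle\lambda\rangle=1+|\lambda|$, and $\|\cdot\|$ for the norm of $L^2(\mathbb R)$. Let $\mathcal H$ be the Sobolev space $H^1(\mathbb R)$ and $\mathcal H_{\mathbb R}$ its real elements. Let $\Pi_\pm$ be the projections onto the Hardy spaces of the upper and lower half-planes, and put $\mathcal H_\pm=\Pi_\pm\mathcal H$. The map $\Pi_-:\mathcal H_{\mathbb R}\to\mathcal H_-$ is an isomorphism, and $\|u\|=\sqrt2\,\|\Pi_-u\|$ for real $u$. If $h\in\mathcal H_+$ and $\operatorname{Im}h\in L^1$, the Cauchy formula gives
$$
\lim_{\lambda\to i\infty}\lambda h(\lambda)=-\frac1\pi\int_{\mathbb R}\operatorname{Im}h\,d\lambda. \tag{2.4}
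$$
We shall often meet functions that are holomorphic in $\mathbb H$, continuous on its closure, and of polynomial growth. Such a function is bounded if it is bounded on $\mathbb R$ (Phragmén–Lindelöf). It is a real polynomial if it is real on $\mathbb R$ (reflection).

**Lemma 2.5.** *Suppose $A\in1+\mathcal H$ has no zeros and has winding number zero. Then $A=\rho e^g$ with $g\in\mathcal H_+$, $\rho>0$ and $\log\rho\in\mathcal H_{\mathbb R}$. The map $u\mapsto\Pi_-(Au)$ is an isomorphism from $\mathcal H_{\mathbb R}$ to $\mathcal H_-$.*

*Proof.* We have $\ell=\log A\in\mathcal H$. Take $g=\Pi_+\ell-\overline{\Pi_-\ell}$ and $\log\rho=2\operatorname{Re}\Pi_-\ell$. Then $\Pi_-(Au)=\Pi_-(e^g\,\Pi_-(\rho u))$. On $\mathcal H_-$, the operator $\Pi_-e^g$ has inverse $\Pi_-e^{-g}$. $\square$

We use the following facts about the Beltrami equation $W_{\bar\zeta}=\nu W_\zeta$ with $\sup|\nu|<1$; see [AB, ES, AIM].

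- If $\nu$ is smooth and compactly supported, there is a unique solution $W=\zeta+O(1/\zeta)$. It is a diffeomorphism of $\mathbb C$, and it depends smoothly on smooth parameters.
- The quasiconformal solution fixing $0$ and $1$ depends holomorphically on holomorphic parameters.
- A locally bounded family of $K$-quasiconformal maps of $\mathbb C$ is normal.

If $\nu$ is supported in $|\zeta|\le r$, then the area theorem and the maximum principle give
$$
|W(\zeta)-\zeta|\le3r\quad\text{on }\mathbb C. \tag{2.6}
$$

**Lemma 2.7** (Conformal welding). *Let $\sigma_s$ be a smooth family of diffeomorphisms of $\mathbb R$, equal to the identity outside a fixed interval. There is a unique pair of functions $\Psi_s^\pm$, holomorphic in the upper and lower half-planes and continuous on their closures, such that*
$$
\Psi_s^-=\Psi_s^+\circ\sigma_s\ \text{ on }\mathbb R,\qquad \Psi_s^\pm(\zeta)=\zeta+O(1/\zeta).
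$$
*They are smooth embeddings of the closed half-planes, they depend smoothly on $s$, and together they form one holomorphic function near $\infty$. If $\sigma_s=\mathrm{id}+O(s^k)$, then $\Psi_s^\pm=\mathrm{id}+O(s^k)$.*

*Proof.* Extend $\sigma_s$ to a smooth family $e_s$ of compactly supported diffeomorphisms of the closed lower half-plane. By Borel's lemma we can arrange that $\bar\partial e_s$ vanishes to infinite order on $\mathbb R$. The Beltrami coefficient of $e_s^{-1}$, extended by zero, is then smooth. If $W_s$ is the corresponding solution, take $\Psi_s^+=W_s$ and $\Psi_s^-=W_s\circ e_s$.

Any other pair, composed with the inverses of these maps, gives a continuous function which is holomorphic off a smooth curve. This function is entire, so it is the identity.

For the last assertion, differentiate the welding relation at $s=0$. Inductively, the $s$-derivatives of $\Psi^\pm$ of orders $1,\dots,k-1$ agree on $\mathbb R$. They therefore form entire functions vanishing at infinity, and so they are zero. $\square$

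## 3. The Main Theorem and the Scattering Curves

We prescribe real data on the plane $\Sigma=\{t=\varepsilon x\}$, where $\varepsilon=0$ or $1$, and we use $(x,y)$ as coordinates on $\Sigma$.

**Case I** ($\varepsilon=0$). The datum is $v|_\Sigma=v_0\in C_c^\infty$. We put $a=\partial_xv_0$.

**Case II** ($\varepsilon=1$). The data are $v|_\Sigma=v_0\in C_c^\infty$ and $v_x|_\Sigma=a\in C_c^\infty$, with $\partial_yv_0>-1$.

In Case I the plane is characteristic. In Case II the inequality says that $Q(dt-dx)<0$, that is, that $\Sigma$ is space-like. In both cases we put $b=\partial_yv_0$ and $d=1+\varepsilon$, and we choose $N$ so that the data are supported in $[-N,N]^2$.

**Theorem 3.1.**

*(a) In Case I, equation (1.1) has a solution $v\in C^\infty(\mathbb R^2\times[0,\infty))$ with initial value $v_0$ which vanishes for $x\ge N$. Any smooth solution on $\mathbb R^2\times[0,T]$ which has the same initial value and vanishes for large $x$ coincides with $v$.*

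*(b) In Case II, equation (1.1) has a unique solution $v\in C^\infty(\mathbb R^3)$ with the given Cauchy data.*

*(c) In both cases $|v(x,y,t)|\le C(1+|t|)^{-1/2}$, where $C$ depends only on the data.*

Negative times in Case I are covered by the symmetry $(x,t)\mapsto(-x,-t)$. We prove (a) and (b) in Section 5, and (c) in Section 6.

The kernel of $\omega_\lambda|_\Sigma$ is determined by the data. It is spanned by $X_\lambda$, where
$$
X_\lambda=(\lambda+a)\partial_x+\bigl(1+\varepsilon b-\varepsilon\lambda(\lambda+a)\bigr)\partial_y,\qquad
\tau_\lambda=y+\varepsilon\lambda x,\qquad \zeta_\lambda=x-\lambda\tau_\lambda. \tag{3.2}
$$
We have $X_\lambda\tau_\lambda=1+\varepsilon b>0$ everywhere, and $X_\lambda\zeta_\lambda=0$ outside the support of the data.

For real $\lambda$, every orbit of $X_\lambda$ therefore runs from $\tau_\lambda=-\infty$ to $\tau_\lambda=+\infty$. There is a unique first integral $\varphi_\lambda$ equal to $\zeta_\lambda$ for $\tau_\lambda\ll0$, and $(\varphi_\lambda,\tau_\lambda)$ are global coordinates on $\Sigma$. For $\tau_\lambda\gg0$ we have $\varphi_\lambda=\sigma_\lambda(\zeta_\lambda)$, where $\sigma_\lambda$ is a compactly supported diffeomorphism of $\mathbb R$.

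**Definition 3.3.** Let $\Psi_\lambda=\Psi_\lambda^+$ be the welding map of $\sigma_\lambda$. The *scattering curves* are $\Gamma_\lambda=\Psi_\lambda(\mathbb R)$, $\lambda\in\mathbb R$. We write $\Psi_\lambda(\xi)=\xi+\chi(\xi,\lambda)$.

**Lemma 3.4.** *For real $\xi,\lambda$ and all $j,k\ge0$,*
$$
|\partial_\xi^j\partial_\lambda^k\chi|\le C_{jk}\,\langle\lambda\rangle^{d-2-k}\bigl(\langle\lambda\rangle^d+|\xi|\bigr)^{-1-j}. \tag{3.5}
$$
*For fixed $q\in\Sigma$, the function $\lambda\mapsto\varphi_\lambda(q)-\zeta_\lambda(q)$ belongs to $\mathcal H_{\mathbb R}$ and equals $-v_0(q)/\lambda+O(\lambda^{-2})$ at infinity.*

*Proof.* For bounded $\lambda$, (3.5) follows from Lemma 2.7 and Cauchy's estimates near $\xi=\infty$.

For large $|\lambda|$ put $\kappa=1/\lambda$. The field $Y_\kappa=\kappa^dX_\lambda$ and the function $\eta_\kappa=\kappa^d\zeta_\lambda$ extend smoothly to $\kappa=0$. There $(Y_0,\eta_0)$ is $(\partial_x,-y)$ in Case I and $(-\partial_y,-x)$ in Case II. Consider the first integral of $Y_\kappa$ which equals $\eta_\kappa$ before the orbits cross the support. After they cross, it equals $T_\kappa(\eta_\kappa)$, where $T_\kappa$ is a family as in Lemma 2.7, smooth across $\kappa=0$.

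A direct computation gives $X_\lambda(\zeta_\lambda-\kappa v_0)=O(\kappa^{2-d})$. Equivalently,
$$
Y_\kappa(\eta_\kappa-\kappa^{d+1}v_0)=O(\kappa^{d+2}).
$$
Integrate this along the orbits. We obtain $T_\kappa=\mathrm{id}+O(\kappa^{d+2})$. We also obtain $\varphi_\lambda=\zeta_\lambda-\kappa v_0+O(\kappa^2)$, with a remainder that is smooth up to $\kappa=0$ on each side. This proves the second assertion.

Let $\Theta_\kappa^\pm$ be the welding maps of $T_\kappa$. The scaling $\eta=\kappa^d\xi$ conjugates $\sigma_\lambda$ to $T_\kappa$ if $\kappa^d>0$. If $\kappa^d<0$, it conjugates $\sigma_\lambda$ to $T_\kappa^{-1}$ and interchanges the half-planes. Hence $\Psi_\lambda(\xi)=\kappa^{-d}\Theta_\kappa^\pm(\kappa^d\xi)$, where $\pm$ is the sign of $\kappa^d$.

By Lemma 2.7, it follows that $\chi=\kappa^2\chi_\pm(\kappa^d\xi,\kappa)$. Here $\chi_\pm(\eta,\kappa)$ is smooth, and it is holomorphic in $\eta$ near $\infty$, where it vanishes. This gives (3.5). $\square$

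We record the consequences of (3.5) that will be used most often:
$$
|\chi|\le C\langle\lambda\rangle^{-2},\qquad |\chi_\xi|+|\chi_\lambda|\le C\langle\lambda\rangle^{-3},\qquad |\partial_\xi^j\partial_\lambda^k\chi|\le C_{jk}\langle\xi\rangle^{-1-j}. \tag{3.6}
$$

**Proposition 3.7.** *There is a continuous function $m_0(q,\lambda)$ on $\Sigma\times\overline{\mathbb H}$ with the following properties. It is holomorphic in $\lambda\in\mathbb H$, it satisfies $X_\lambda m_0=0$ and $|m_0-\zeta_\lambda|\le C\langle\lambda\rangle^2$, and*
$$
m_0(q,\lambda)=\Psi_\lambda(\varphi_\lambda(q))\qquad\text{for }\lambda\in\mathbb R.
$$

*Proof.* Let $\lambda\in\mathbb H$. The ratio of the components of $X_\lambda$ is $(1+\varepsilon b)/(\lambda+a)-\varepsilon\lambda$, which has negative imaginary part. Thus $X_\lambda m_0=0$ is a Beltrami equation in the coordinate $\zeta_\lambda$, with compactly supported coefficient. Let $m_0=\zeta_\lambda+O(1/\zeta_\lambda)$ be its solution. The stated bound follows from (2.6).

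In a fixed complex coordinate on $\Sigma$, the coefficient is holomorphic in $\lambda$, and hence so is the solution fixing $0$ and $1$. That solution differs from $m_0$ by an affine map, whose coefficients are Cauchy integrals over a fixed large circle in $\Sigma$. So $m_0$ is holomorphic in $\lambda$.

Now let $\lambda=\alpha+i\delta$ tend to $\alpha_0\in\mathbb R$. Introduce the diffeomorphisms $\Sigma\to\mathbb C$ given by
$$
G=\varphi_\alpha-i\delta(1+\varepsilon\alpha^2)\tau_\alpha,\qquad G_0=\zeta_\alpha-i\delta(1+\varepsilon\alpha^2)\tau_\alpha .
$$
The difference $G-G_0$ is bounded. By (3.2), $\zeta_\lambda=B(G_0)$ for a real linear map $B=\mathrm{id}+O(\delta)$.

We have $X_\lambda=X_\alpha+i\delta Z+\varepsilon\delta^2\partial_y$, where $Z=\partial_x-\varepsilon(2\alpha+a)\partial_y$. Also
$$
\omega_\alpha(Z)=1+\varepsilon b+\varepsilon(\alpha+a)^2>0 .
$$
Since $d\varphi_\alpha$ is a positive multiple of $\omega_\alpha|_\Sigma$, the function $Z\varphi_\alpha$ lies between two positive constants. In the coordinate $G=G_1+iG_2$, the map $W=m_0\circ G^{-1}$ satisfies
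$$
\bigl(Z\varphi_\alpha+O(\delta)\bigr)\,\partial_1W+i\bigl((1+\varepsilon\alpha^2)(1+\varepsilon b)+O(\delta)\bigr)\,\partial_2W=0 .
$$
So $W$ is $K$-quasiconformal, with $K$ independent of small $\delta$. Moreover $W-B$ is uniformly bounded. Hence these maps form a normal family. Let $W_0$ be a limit.

Outside a strip $|G_2|\le C\delta$, the function $m_0$ is holomorphic in $\zeta_\lambda=B(G_0)$. Above this strip $G=G_0$, and below it $G=\sigma_\alpha(\operatorname{Re}G_0)+i\operatorname{Im}G_0$. Consequently $W_0(\zeta)$ is holomorphic in the upper half-plane, and $W_0(\sigma_{\alpha_0}(\operatorname{Re}\zeta)+i\operatorname{Im}\zeta)$ is holomorphic in the lower one. Both are $\zeta+O(1/\zeta)$, because the normalization of $m_0$ holds uniformly outside a fixed disk.

By Lemma 2.7, $W_0=\Psi_{\alpha_0}$ on $\overline{\mathbb H}$. Therefore $m_0(q,\lambda)=W(G(q))$ tends to $\Psi_{\alpha_0}(\varphi_{\alpha_0}(q))$, locally uniformly in $q$. $\square$

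## 4. The Factorization Problem

For $(x,y,t)\in\mathbb R^3$ put $P(\lambda)=x-\lambda y-\lambda^2t$. We look for $u\in\mathcal H_{\mathbb R}$ such that
$$
h:=u+\chi(P+u,\cdot)\in\mathcal H_+,\qquad\text{that is,}\qquad \Pi_-\bigl(u+\chi(P+u,\cdot)\bigr)=0. \tag{4.1}
$$
With $\xi=P+u$ and $m=P+h$, this reads $\Psi_\lambda(\xi)=m$. If $\xi$ and $m$ are regarded as maps of the variable $x$, the given loop $\Psi_\lambda$ is thereby split into a real factor and a factor holomorphic in $\lambda$. The times $y,t$ enter only through the translation by $-\lambda y-\lambda^2t$.

**Theorem 4.2.** *For every $(x,y,t)\in\mathbb R^3$, problem (4.1) has exactly one solution. In Case II, $u\in\mathcal H$ and $\chi(P+u,\cdot)\in\mathcal H\cap L^1$ are smooth functions of $(x,y,t)$. In Case I they are smooth for $t\neq0$, and they and all their derivatives in $x,y$ are continuous on $\mathbb R^3$.*

We break the proof into several steps. Note first that (4.1) and (3.6) imply
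$$
\|u\|\le\sqrt2\,\|\chi(P+u,\cdot)\|\le C, \tag{4.3}
$$
with $C$ independent of $(x,y,t)$.

**Lemma 4.4.** *Problem (4.1) has at most one solution. Its linearization in $u$ is everywhere an isomorphism $\mathcal H_{\mathbb R}\to\mathcal H_-$.*

*Proof.* Given $u_1,u_2\in\mathcal H_{\mathbb R}$, put $\xi_i=P+u_i$ and
$$
A(\lambda)=\int_0^1\Psi_\lambda'\bigl(\xi_2+s(\xi_1-\xi_2)\bigr)\,ds .
$$
By (3.5), $A\in1+\mathcal H$. Each value of $A$ is a difference quotient or a derivative of an embedding, so $A$ has no zeros. Replacing $\xi_i$ by $\xi_i-r$ and letting $r\to\infty$ deforms $A$ to $1$ through such functions. So the winding number is zero, and Lemma 2.5 applies.

Two solutions satisfy $\Pi_-(A(u_1-u_2))=0$, and hence they coincide. The linearization is the operator of Lemma 2.5 with $u_1=u_2$. $\square$

The next lemma replaces the smallness assumption. Although $\arg\Psi_\lambda'$ may be large, most of it can be absorbed in a holomorphic factor with uniform bounds.

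**Lemma 4.5.** *For every compact set $K\subset\mathbb R^3$ there is a constant $C$ with the following property. If $u$ solves (4.1) at a point of $K$, then $\Psi_\lambda'(P+u)=e^{g+\beta}$ on $\mathbb R$, where*
$$
g\in H^\infty(\mathbb H),\qquad |g|+|\beta|\le C,\qquad |\operatorname{Im}\beta|\le\tfrac12 .
$$

*Proof.* Let $M=1+\sup|\chi|$ and $S=\{w:|\operatorname{Im}w|\le M-1\}$. On $\mathbb R$ we have $\operatorname{Im}h=\operatorname{Im}\chi$, so $h(\overline{\mathbb H})\subset S$. Let $\mathcal R$ be the algebra of rational functions whose only poles on the Riemann sphere are at $\pm iM$. For $r\in\mathcal R$, the function $r\circ h$ is holomorphic in $\mathbb H$ and is bounded by $\sup_S|r|$. This bound does not depend on the solution.

Let $\ell(\xi,\lambda)=\log\Psi_\lambda'(\xi)$ be the branch which is holomorphic for $\xi\in\mathbb H$ and vanishes at $\xi=\infty$. By (3.5), it extends continuously to $(\mathbb R\cup\infty)^2$ and vanishes for $\lambda=\infty$.

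Fix $\lambda\in\mathbb R$ and a point of $K$. The set $(\Gamma_\lambda-P(\lambda))\cup\{\infty\}$ is a Jordan curve which lies in $S\cup\{\infty\}$ and separates $iM$ from $-iM$. By Walsh's theorem [G], $\mathcal R$ is dense in the continuous functions on this curve. So there is $r\in\mathcal R$ with
$$
\bigl|\ell(\xi,\lambda)-r\bigl(\Psi_\lambda(\xi)-P(\lambda)\bigr)\bigr|<\tfrac14\qquad\text{for all }\xi\in\mathbb R\cup\infty .
$$
The same $r$ works for all nearby $(\lambda,x,y,t)$, and $r=0$ works near $\lambda=\infty$.

Take a partition of unity on the compact space $(\mathbb R\cup\infty)\times K$. We obtain finitely many $r_j\in\mathcal R$ and continuous functions $c_j$ such that $\sum c_jr_j$ satisfies the same inequality everywhere. Now replace each $c_j$ by a Fejér mean in the variable $z=(\lambda-i)/(\lambda+i)$, at the cost of a further error of $\frac14$.

Put $\xi=P+u$, so that $\Psi_\lambda(\xi)-P=h$. We find
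$$
|\ell(P+u,\lambda)-E|\le\tfrac12,\qquad E=\sum_{|k|\le n}z^kf_k .
$$
Here each $f_k$ is a linear combination of the functions $r_j\circ h$. Thus $f_k\in H^\infty(\mathbb H)$, and both $n$ and the bounds on the $f_k$ depend only on $K$.

The negative powers of $z$ in $E$ involve only the first $n$ Taylor coefficients of the $f_k$ at $z=0$. Hence $E=E_++\bar e$ on $\mathbb R$, where $E_+\in H^\infty(\mathbb H)$ and $e$ is a polynomial in $z$. Both are bounded in terms of $K$. It remains to take $g=E_+-e$ and $\beta=(\ell-E)+2\operatorname{Re}e$. $\square$

**Lemma 4.6.** *The solutions of (4.1) at the points of a compact set $K$ are bounded in $\mathcal H$.*

*Proof.* Differentiation in $\lambda$ gives
$$
h'=e^{g+\beta}u'+f,\qquad f=\chi_\xi P'+\chi_\lambda .
$$
By (3.6), $|f|\le C\langle\lambda\rangle^{-2}$, whatever $u$ may be. Since $e^{-g}h'$ belongs to the Hardy space of $\mathbb H$, we get
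$$
\|\Pi_-(e^\beta u')\|\le\|e^{-g}f\|\le C .
$$
The function $w=e^{\operatorname{Re}\beta}u'$ is real, and $|e^{i\operatorname{Im}\beta}-1|\le\frac12$. Therefore
$$
\Bigl(\frac1{\sqrt2}-\frac12\Bigr)\|w\|\le\|\Pi_-(e^{i\operatorname{Im}\beta}w)\|\le C .
$$
This bounds $\|u'\|$, and (4.3) bounds $\|u\|$. $\square$

*Proof of Theorem 4.2.* Consider a derivative of $\chi(P+u,\lambda)$ of total order $j$ in $(x,y,t,u)$, which has order $j_1$ in $y$ and $j_2$ in $t$. It equals $\pm\lambda^{j_1+2j_2}\partial_\xi^j\chi$. Let $(x,y,t,u)$ range over a bounded set, and suppose that $d=2$, or $j_2=0$, or $t$ stays away from zero. In the last case $|P+u|\ge c\lambda^2$ for large $\lambda$. In each case, (3.5) bounds this derivative by $C\langle\lambda\rangle^{-2}$, and its $\lambda$-derivative by $C\langle\lambda\rangle^{-2}(1+|u'|)$.

By dominated convergence, the map $(u,x,y,t)\mapsto\chi(P+u,\cdot)\in\mathcal H\cap L^1$ is smooth in $u$ and has the regularity in $(x,y,t)$ stated in the theorem. Let $\Omega\subset\mathbb R^3$ be the set where (4.1) is solvable. By Lemma 4.4 and the implicit function theorem, $\Omega$ is open, and the solution has the stated regularity there.

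The set $\Omega$ is also closed. Indeed, given a convergent sequence in $\Omega$, Lemma 4.6 provides a subsequence of the solutions which converges weakly in $\mathcal H$ and locally uniformly. By (3.6) we can pass to the limit in (4.1).

Finally, $\Omega$ contains $\Sigma$. At $q\in\Sigma$ we have $P=\zeta_\lambda(q)$. Put $u=\varphi_\lambda(q)-\zeta_\lambda(q)$, which lies in $\mathcal H_{\mathbb R}$ by Lemma 3.4. By Proposition 3.7, $h=m_0(q,\cdot)-P$ extends holomorphically to $\mathbb H$ with polynomial growth. On $\mathbb R$ we have $\lambda h\to-v_0(q)$ at both ends. Hence $(\lambda+i)h$ is bounded, $h\in\mathcal H_+$, and
$$
\lim_{\lambda\to i\infty}\lambda h(\lambda)=-v_0(q)\qquad(q\in\Sigma). \tag{4.7}
$$
Thus $\Omega=\mathbb R^3$. $\square$

## 5. Existence and Uniqueness of Global Solutions

With $u$ as in Theorem 4.2, define
$$
v(x,y,t)=\frac1\pi\int_{\mathbb R}\operatorname{Im}\chi\bigl(P(\lambda)+u(\lambda),\lambda\bigr)\,d\lambda=-\lim_{\lambda\to i\infty}\lambda h(\lambda). \tag{5.1}
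$$
The two expressions agree by (2.4). The function $v$ has the regularity described in Theorem 4.2, and (5.1) may be differentiated.

**Proposition 5.2.** *The function $v$ satisfies (1.1), for $t\ne0$ in Case I and everywhere in Case II. On the same set, $d\xi=\xi_x\,\omega_\lambda$ and $\xi_x>0$ for every real $\lambda$.*

*Proof.* Write $\Psi_\lambda'(\xi)=\rho e^g$ as in Lemma 2.5. On $\mathbb R$ we have $e^{-g}dm=\rho\,d\xi$, where $d$ acts on $(x,y,t)$. Hence $e^{-g}m_x$, $e^{-g}m_y$ and $e^{-g}m_t$ are real polynomials in $\lambda$.

The first of them tends to $1$ at infinity. So $m_x=e^g$ has no zeros, and $\xi_x=1/\rho>0$. As $\lambda\to i\infty$, (5.1) gives
$$
m_x=1-v_x/\lambda+o(1/\lambda),\qquad m_y=-\lambda+o(1),\qquad m_t-\lambda m_y=h_t-\lambda h_y\to v_y .
$$
This identifies the other two polynomials:
$$
m_y/m_x=-(\lambda+v_x),\qquad (m_t-\lambda m_y)/m_x=v_y .
$$
These relations are (2.2), so (1.1) follows. $\square$

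*Proof of Theorem 3.1 (a), (b).*

*The initial values.* By (4.7), $v|_\Sigma=v_0$. In Case II we must also check the transversal derivative. On $\Sigma$ we have $m=m_0$, so $X_\lambda m=0$, and hence $\omega_\lambda(X_\lambda)=0$ for the form $\omega_\lambda$ built from $v$. Since $v_y=b$ on $\Sigma$, this expression equals $(1+b)(a-v_x)$. Thus $v_x|_\Sigma=a$.

*The region $x>N$ in Case I.* Let $x>N$ and $t>0$. For $\lambda\in\overline{\mathbb H}$ consider the point
$$
q(\lambda)=\bigl(x+|\lambda|^2t,\ y+2t\operatorname{Re}\lambda\bigr)\in\Sigma .
$$
It lies outside the support of the data, and $\zeta_\lambda(q(\lambda))=P(\lambda)$. Outside the support, $m_0=\Phi(\zeta_\lambda,\lambda)$ with $\Phi$ holomorphic in its first argument. By Cauchy's formula, $\Phi$ is holomorphic in the second argument as well. Hence
$$
h(\lambda)=m_0(q(\lambda),\lambda)-P(\lambda)
$$
is holomorphic in $\mathbb H$, continuous on its closure, and of polynomial growth.

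On $\mathbb R$, it equals $u+\chi(P+u,\cdot)$ with $u=\varphi_\lambda(q(\lambda))-P(\lambda)$. This $u$ is smooth. It vanishes for large $|\lambda|$, because then $|P(\lambda)|>N\langle\lambda\rangle$ and the orbit through $q(\lambda)$ misses the support. By (3.5), $h=O(\lambda^{-3})$ on $\mathbb R$, and hence in $\mathbb H$. So $u$ is the solution of (4.1), and $v(x,y,t)=0$.

It follows that, for $t>0$,
$$
v_t=\int_x^\infty(v_{yy}+v_xv_{xy}-v_yv_{xx})\,dx' .
$$
All derivatives of $v$ in $x,y$ are continuous up to $t=0$. By induction, this formula shows that $v$ is smooth up to $t=0$. By Proposition 5.2, so is $\xi$.

*Uniqueness.* Let $\tilde v$ be another solution. The difference $w=\tilde v-v$ satisfies the linear equation
$$
w_{xt}+w_{yy}+v_xw_{xy}-v_yw_{xx}+\tilde v_{xy}w_x-\tilde v_{xx}w_y=0,
$$
whose principal symbol is the form $Q$ of $v$. We need a time function for $Q$ with compact sublevel sets in the regions concerned.

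Let $\psi\ge0$ be an even smooth function supported in $(-1,1)$, with integral $1$ and second moment $\mu\in(0,1)$. Put
$$
\vartheta_j=\int\xi(\lambda)\,\psi(\lambda-j)\,d\lambda\quad(j=0,\pm2),\qquad \vartheta=\log\sum_je^{-\vartheta_j}.
$$
By Proposition 5.2, $d\vartheta$ is a positive superposition of the covectors $-\omega_\lambda$. By (2.3), it is time-like and has the time orientation of $dt$. In Case II, $dt-dx$ has the same orientation along $\Sigma$. By (4.3),
$$
\vartheta_j=x-jy-(j^2+\mu)t+O(1)
$$
uniformly on $\mathbb R^3$.

In Case I, let $D=\{0\le t\le T,\ x\le N'\}$, where $N'$ is so large that $w=0$ for $x\geq N'-1$. In Case II, let $D=\{t\ge x\}$. The last formula shows that $D_l=D\cap\{\vartheta\le l\}$ is compact for every $l$.

Apply the standard energy inequality for linear wave operators [H] on $D_l$, with the time-like multiplier $\operatorname{grad}\vartheta$ and the weight $e^{-k\vartheta}$, where $k$ is large. The fluxes through $\vartheta=l$ and $t=T$ have the favourable sign. The flux through $x=N'$ is zero. So is the flux through $\Sigma$: in Case II the Cauchy data of $w$ vanish, and in Case I the flux through a characteristic plane involves only $w$ and its tangential derivatives.

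Hence $w=0$ on every $D_l$, and so on $D$. In Case II, the half-space $t\le x$ is treated in the same way, using $\log\sum_je^{\vartheta_j}$. $\square$

## 6. Long Time Behaviour

### 1° The decay estimate

*Proof of Theorem 3.1 (c).* By (5.1) and (3.6), $v$ is bounded. Choose $C_0$ with $|\chi|\le C_0\langle\xi\rangle^{-1}$. For $t\ne0$, completing the square in $P$ gives
$$
I:=\int\frac{d\lambda}{\langle P\rangle}\le|t|^{-1/2}\sup_{c\in\mathbb R}\int\frac{d\nu}{\langle c-\nu^2\rangle}\le C|t|^{-1/2}.
$$
Let $E$ be the set of $\lambda$ where $|P|>4C_0$ and $|u|>|P|/2$. Its measure is at most $\|u\|^2/(4C_0^2)$. Outside $E$ we have $|\chi(P+u,\lambda)|\le C\langle P\rangle^{-1}$. By the first inequality in (4.3),
$$
\|u\|^2\le CI+2C_0^2|E|\le CI+\tfrac12\|u\|^2 .
$$
Thus $\|u\|^2\le CI$, and $\pi|v|\le CI+C_0|E|\le CI$. $\square$

### 2° The limiting profile

Fix $\lambda_0\in\mathbb R$ and write $\Psi=\Psi_{\lambda_0}$. For $s\in\mathbb R$, let $f$ map $\mathbb H$ conformally onto the slit plane $\mathbb C\setminus\Psi((-\infty,s])$, with $f(\infty)=\infty$. Since $\Psi$ is conformal near $\infty$, reflection shows that $\Psi^{-1}\circ f$ has a double pole at $\infty$, with real Laurent coefficients. After a real affine change of the variable,
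$$
f(\nu)=c-\nu^2-F/\nu+O(\nu^{-2}),\qquad c,F\in\mathbb R. \tag{6.1}
$$
On $\mathbb R$ we have $f=\Psi(c-\nu^2+u)$ with $u\in\mathcal H_{\mathbb R}$. Here smoothness follows from the Kellogg–Warschawski theorem [Po], after the tip of the slit has been opened by a square root. Thus $u$ solves the equation
$$
\Pi_-\bigl(u+\chi(c-\nu^2+u,\ \lambda_0+\varsigma\nu)\bigr)=0 \tag{6.2}
$$
with $\varsigma=0$.

Let $s>s_0$, and let $f_0$ be the map belonging to $s_0$. By (6.1), $c(s)-c(s_0)$ is twice the half-plane capacity of the arc $f_0^{-1}(\Psi((s_0,s]))$. So $c(s)$ is continuous and strictly increasing. It tends to $+\infty$ with $s$, since the height of this arc does.

The argument of 1° applies to (6.2) and bounds $\|u\|$ independently of $s$. Since $c-\nu^2+u\le s$, we get $c\le s+C$, so $c\to-\infty$ as $s\to-\infty$. We may therefore use $c\in\mathbb R$ as the parameter, and write $f=f(\nu,c)$ and $F=F(c,\lambda_0)$.

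**Theorem 6.3.** *In both Cases I and II, for every $\lambda_0\in\mathbb R$,*
$$
\lim_{t\to+\infty}\sqrt t\;v\bigl(c-\lambda_0^2t,\,-2\lambda_0t,\,t\bigr)=F(c,\lambda_0),
$$
*locally uniformly in $c$, together with all derivatives in $c$. The slit maps satisfy Loewner's equation*
$$
\partial_cf=-\frac{\partial_\nu f}{2(\nu-U)},\qquad U=-\partial_cF. \tag{6.4}
$$
*Thus $-\sqrt t\,v_x$ converges to the Loewner driving function of the curve $\Gamma_{\lambda_0}$ (compare [RW]). The function $F$ vanishes identically only if $v\equiv0$, so the rate in Theorem 3.1 (c) is sharp for all nonzero data.*

*Proof.* At the point in question,$P=c-\nu^2$ with $\nu=\sqrt t\,(\lambda-\lambda_0)$. In the variable $\nu$, problem (4.1) becomes (6.2) with $\varsigma=t^{-1/2}$.

By the last estimate in (3.6), the map
$$
(u,c,\varsigma)\mapsto\chi(c-\nu^2+u,\lambda_0+\varsigma\nu)\in\mathcal H\cap L^1
$$
is smooth in $(u,c)$, and all these derivatives are continuous up to $\varsigma=0$. The proof of Lemma 4.4 applies at $\varsigma=0$. It shows that the solution given by the slit map is unique and that the linearization there is invertible.

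By the implicit function theorem, this solution is smooth in $c$ and continues to small $\varsigma>0$. By uniqueness, the continuation is the solution of (4.1). Now (5.1), (2.4) and (6.1) give
$$
\sqrt t\,v=\frac1\pi\int\operatorname{Im}\chi\,d\nu\ \longrightarrow\ \frac1\pi\int\operatorname{Im}f\,d\nu=F,
$$
together with all derivatives in $c$.

As in Proposition 5.2, $\partial_cf$ has no zeros and $\partial_\nu f/\partial_cf$ is a real polynomial. By (6.1), this polynomial is $-2\nu-2\partial_cF$, which proves (6.4).

Suppose that $F(\cdot,\lambda_0)\equiv0$. Then (6.4) says that $f$ depends only on $c-\nu^2$. The resulting function is holomorphic off $(-\infty,c]$ for every $c$, so it is entire, and by (6.1) it is the identity. Hence $\Gamma_{\lambda_0}=\mathbb R$. If this holds for every $\lambda_0$, then $\operatorname{Im}\chi\equiv0$, and $v\equiv0$ by (5.1). $\square$

## References

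[AB] L. Ahlfors and L. Bers, Riemann's mapping theorem for variable metrics, *Ann. of Math.* 72 (1960).

[A] S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I, *Invent. Math.* 145 (2001).

[AIM] K. Astala, T. Iwaniec and G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton University Press, 2009.

[D] M. Dunajski, A class of Einstein–Weyl spaces associated to an integrable system of hydrodynamic type, *J. Geom. Phys.* 51 (2004).

[ES] C. J. Earle and A. Schatz, Teichmüller theory for surfaces with boundary, *J. Differential Geom.* 4 (1970).

[F] F. Forstnerič, Polynomial hulls of sets fibered over the circle, *Indiana Univ. Math. J.* 37 (1988).

[G] T. W. Gamelin, *Uniform Algebras*, Prentice-Hall, 1969.

[GSW] P. G. Grinevich, P. M. Santini and D. Wu, The Cauchy problem for the Pavlov equation, *Nonlinearity* 28 (2015).

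[H] L. Hörmander, *Lectures on Nonlinear Hyperbolic Differential Equations*, Springer, 1997.

[LM] C. LeBrun and L. J. Mason, The Einstein–Weyl equations, scattering maps, and holomorphic disks, *Math. Res. Lett.* 16 (2009).

[L] L.-C. Li, Classical $r$-matrices and compatible Poisson structures for Lax equations on Poisson algebras, *Comm. Math. Phys.* 203 (1999); arXiv:math-ph/0506029.

[MS1] S. V. Manakov and P. M. Santini, On the solutions of the dKP equation: the nonlinear Riemann–Hilbert problem, longtime behaviour, implicit solutions and wave breaking, *J. Phys. A* 41 (2008).

[MS2] S. V. Manakov and P. M. Santini, On the solutions of the second heavenly and Pavlov equations, *J. Phys. A* 42 (2009).

[MAS] L. Martínez Alonso and A. B. Shabat, Energy-dependent potentials revisited: a universal hierarchy of hydrodynamic type, *Phys. Lett. A* 300 (2002).

[P] M. V. Pavlov, Integrable hydrodynamic chains, *J. Math. Phys.* 44 (2003).

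[Po] Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.

[RW] S. Rohde and Y. Wang, The Loewner energy of loops and regularity of driving functions, *Int. Math. Res. Not.* (2021).

[STS] M. A. Semenov-Tian-Shansky, What is a classical $r$-matrix?, *Funct. Anal. Appl.* 17 (1983).

[Sh] A. I. Shnirel'man, The degree of a quasi-ruled mapping and a nonlinear Hilbert problem, *Mat. Sb.* 89 (1972).

[TT] K. Takasaki and T. Takebe, Integrable hierarchies and dispersionless limit, *Rev. Math. Phys.* 7 (1995).

[Wu] D. Wu, The Cauchy problem for the Pavlov equation with large data, *J. Differential Equations* 263 (2017).

[Z] I. Zakharevich, Nonlinear wave equation, nonlinear Riemann problem, and the twistor transform of Veronese webs, arXiv:math-ph/0006001.
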